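\documentclass[11pt]{amsart}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[left=3cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}

\DeclareMathOperator\E{E}
\DeclareMathOperator\G{G}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Map{Map}
\DeclareMathOperator\coker{coker}
\newcommand\m{\mathfrak m}
\newcommand\p{\mathfrak p}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\A{\mathbb A}
\newcommand\PP{\mathbb P}
\newcommand\Gm{\mathbb G_m}
\newcommand\cB{\mathcal B}
\newcommand\cK{\mathcal K}
\newcommand\cO{\mathcal O}
\newcommand\cT{\mathcal T}
\newcommand\D{\mathbf D}
\newcommand\tM{\widetilde M}
\newcommand\cdh{\mathrm{cdh}}

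\title{Nil-groups of Chevalley groups over singular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In this article we solve the $K_1$-analogue of Serre's problem for Chevalley groups
over all commutative $\Q$-algebras, regular or not. Let $\Phi$ be an irreducible root
system of rank $l\ge2$ and let $d_1,\dots,d_l$ be the degrees of its Weyl group.
Denote by $NK_1(\Phi,R)$ the nil-group of the nonstable $K_1$-functor of the simply
connected group $\G(\Phi,-)$, and by $NK_1^{(q)}(R)$ the eigenspace of weight $q$ for
the Adams operations on $NK_1(R)\otimes\Q$.

\begin{thm*}
For every commutative $\Q$-algebra $R$ there is a natural isomorphism
$$NK_1(\Phi,R)\cong NK_1^{(d_1)}(R)\oplus\dots\oplus NK_1^{(d_l)}(R).$$
Thus, $\G(\Phi,R[t])=\G(\Phi,R)\E(\Phi,R[t])$ if and only if these $l$ eigenspaces vanish.
\end{thm*}

For regular rings both sides are zero by results of A.~Suslin, T.~Vorst, E.~Abe, and
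A.~Stavrova. Over an arbitrary commutative ring the formula holds after tensoring with
$\Q$, and $NK_1(\Phi,R)[1/n]\cong NK_1(\Phi,R[1/n])$ for every positive integer $n$.
\end{abstract}
\maketitle

\section*{Introduction}

In this article we compute the obstruction to homotopy invariance of the nonstable
$K_1$-functor $K_1(\Phi,R)=\G(\Phi,R)/\E(\Phi,R)$ of a simply connected Chevalley group of
rank at least $2$. The $K_1$-analogue of Serre's problem asks for which rings $R$ one has
$\G(\Phi,R[t])=\G(\Phi,R)\E(\Phi,R[t])$. The failure of this equality is measured by the
nil-group
$$NK_1(\Phi,R)=\ker\bigl(K_1(\Phi,R[t])\xrightarrow{\,t\mapsto0\,}K_1(\Phi,R)\bigr).$$

Suslin~\cite{Suslin} showed that the nil-group of $\SL_n$, $n\ge3$, vanishes for polynomial
rings over a field, and Vorst~\cite{Vorst} extended this to regular rings of geometric origin.
Other Chevalley groups were treated by Abe~\cite{Abe}. Stavrova proved the vanishing for all
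$\Phi$ and all regular rings containing a field~\cite{Stavrova}, and later for a large class
of regular rings of mixed characteristic~\cite{StavrovaDedekind}. For singular rings the
nil-group can be nontrivial. By a computation of Srinivas~\cite{Srinivas} this happens already
for the cone over a conic.

In the singular case the existing theory is a stable one. Weibel~\cite{WeibelNK}, building on
work of Bloch and Stienstra, showed that Bass' group $NK_1(R)$ is a continuous module over the
big Witt vectors. In particular, it is uniquely divisible if $R\supseteq\Q$; see
also Basu~\cite{Basu}. Corti\~nas, Haesemeyer, Walker, and Weibel~\cite{CHWW} expressed its
Adams eigenspaces in characteristic zero through the cdh-cohomology of differential forms.
The Witt vector action is built from tensor products and transfers. Both operations enlarge
matrices, so neither is available inside a fixed Chevalley group. Suslin's stability
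theorem~\cite{Suslin} carries the stable results over to $\SL_n$ with $n\ge\max(3,\dim R+2)$.
Below the stable range, Rao and Sharma~\cite{RaoSharma} proved that the linear and symplectic
nil-groups are abelian. We are not aware of a published computation of these groups, or even
of a proof that they are torsion-free in characteristic zero.

Our main result, Theorem~\ref{main}, determines $NK_1(\Phi,R)$ for every $\Phi$ of rank
at least $2$ and every $\Q$-algebra $R$. No relation between the rank and the dimension is
imposed. For other rings the theorem determines the nil-group up to torsion at the primes
which are not invertible in $R$. We do not compute this torsion. The answer depends on $\Phi$
only through the degrees of the Weyl group, and each degree matters. For example, over the
ordinary double point of dimension $2d-2$ homotopy invariance holds precisely when $d$ is not
one of the degrees (Corollary~\ref{cone}).

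The central step is the polynomiality principle (Theorem~\ref{polynomial}). It says that for
a polynomial matrix $g(t)$ with $g(0)=1$ the class of $g(a)$ in $K_1(\Phi,-)$ is a polynomial
function of $a$, in the sense that its differences of high order vanish. This takes the place
of the Witt vector action. To prove it we attach to a matrix with rational entries its
polar part at infinity. The polar part is first constructed over local rings and then
globalized by the dilation principle. Once the nil-group is known to be a $\Q$-vector space,
it is enough to compute modulo torsion. This is done on smooth varieties, starting from a
theorem of Asok, Fasel, and Hopkins~\cite{AFH} on rational motivic spheres.

Sections~\ref{notation}--\ref{PolySection} are elementary and apply to all commutative rings.
Motivic homotopy theory appears only in section~\ref{rational}, and only
Corollary~\ref{ModTorsion} of that section is used afterwards. A reader interested in algebras
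over an algebraically closed field does not need section~\ref{descent}.

\section{Notation and preliminaries}\label{notation}

By a ring we mean a commutative unital ring, not necessarily noetherian. We write $A_s$ and
$A_\p$ for the localizations of $A$ at an element $s$ and at a prime ideal $\p$, and
$M_\Q=M\otimes\Q$ for an abelian group $M$.

\textit{Throughout the article $\Phi$ is a reduced irreducible root system of rank $l\ge2$ and
$\G=\G(\Phi,-)$ is the simply connected Chevalley--Demazure group scheme.}
We fix a closed embedding of $\G$ into a special linear group over $\Z$ and treat elements
of $\G(A)$ as matrices. If $A$ is a subring of $B$, then $\G(A)$ consists of the
matrices from $\G(B)$ with entries in $A$. For an ideal $I$ of $A$ the kernel of
$\G(A)\to\G(A/I)$ is denoted by $\G(A,I)$.

The elementary subgroup $\E(A)=\E(\Phi,A)$ is generated by the root elements $x_\alpha(a)$,
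$\alpha\in\Phi$, $a\in A$. It is normal in $\G(A)$ by Taddei~\cite{Taddei}. We abbreviate
$$K(A)=K_1(\Phi,A),\qquad N(A)=NK_1(\Phi,A)\le K(A[t]).$$
The functor $K$ commutes with filtered colimits and is trivial on local rings.
Every element of $N(A)$ is represented by a matrix from $\G(A[t],tA[t])$.
The following conventions are used.
\begin{itemize}
\item
We write $N_z(A)$ instead of $N(A)$ to indicate that the variable is $z$.
\item
If $\xi\in K(A[t])$ and $b$ is an element of an $A$-algebra $B$, then $\xi(b)\in K(B)$ is
the image of $\xi$ under $t\mapsto b$. The same notation serves for several variables.
\item
For $a\in A$ the dilation $[a]$ is the endomorphism $\xi\mapsto\xi(at)$ of $N(A)$.
\end{itemize}

The first two statements go back to Suslin~\cite{Suslin}. For Chevalley groups see
Abe~\cite{Abe} and Apte--Stepanov~\cite[Theorems~6.3 and~7.1]{ApteStepanov}. Without any
restriction on the ring they are proved by Petrov and
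Stavrova~\cite[Lemmas~14, 15, and~17]{PetrovStavrova}.

\begin{lemma}[Dilation Principle]\label{dilation}
Let $s\in A$.
\begin{enumerate}
\item If $\xi\in N(A)$ is trivial in $N(A_s)$, then $[s^n]\xi$ is trivial for all large $n$.
\item If $\eta\in N(A_s)$, then $[s^n]\eta$ comes from $N(A)$ for all large $n$.
\end{enumerate}
\end{lemma}

Part (2) is just clearing of denominators. One dilation makes a representative of $\eta$
liftable to a matrix over $A[t]$ congruent to $1$ modulo $t$, and a second one makes the lift
satisfy the equations of $\G$.

\begin{lemma}[Local-Global Principle]\label{LGP}
The map $N(A)\to\prod_\m N(A_\m)$, where $\m$ runs over the maximal ideals of $A$, is injective.
\end{lemma}

We also need two facts concerning the projective line. The second one follows from the
openness of the big cell in the loop group.

\begin{lemma}[{Stavrova~\cite[Theorem~1.1]{Stavrova}}]\label{P1}
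If $\xi\in K(A[z])$ and $\eta\in K(A[z^{-1}])$ have the same image in $K(A[z^{\pm1}])$, then
$\xi$ comes from $K(A)$.
\end{lemma}

\begin{lemma}[{see Faltings~\cite[Section~2]{Faltings}}]\label{BigCell}
Let $A$ be a local ring with residue field $F$. The kernel of
$\G\bigl(A((u))\bigr)\to\G\bigl(F((u))\bigr)$ is contained in $\G(A[u^{-1}])\G(A[[u]])$.
\end{lemma}

The next argument is taken from~\cite{RaoSharma}, where it is applied to classical groups.
It has its origin in Bak's work~\cite{Bak}.

\begin{lemma}\label{central}
Let $\xi\in N(A)$ and let $b$ be an element of an $A$-algebra $B$. Then $\xi(b)$ is central
in $K(B)$. In particular, $N(A)$ is abelian.
\end{lemma}

\begin{proof}
Represent $\xi$ by $g\in\G(A[t],tA[t])$ and take $h\in\G(B)$. The commutator $[g(t),h]$
defines an element of $N(B)$. This element is trivial in each $N(B_\m)$, because $h$ is
elementary over $B_\m$. By Lemma~\ref{LGP} the commutator is elementary. Put $t=b$.
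\end{proof}

From now on we use additive notation for $N(A)$ and for products of the classes $\xi(b)$.

\section{Patching}\label{patching}

Lemma~\ref{LGP} says that $N$ is a separated presheaf on affine schemes. The following
statement shows that it is a sheaf. The proof uses Quillen's telescoping
argument~\cite{Quillen}, this time to construct an element rather than to show that one is trivial.

\begin{lemma}\label{sheaf}
Let $s_1,\dots,s_m$ generate the unit ideal of $A$. Suppose that $\xi_j\in N(A_{s_j})$ are
such that $\xi_i$ and $\xi_j$ agree in $N(A_{s_is_j})$ for all $i,j$. Then there exists
$\xi\in N(A)$ whose image in $N(A_{s_j})$ is $\xi_j$ for every $j$.
\end{lemma}

\begin{proof}
Put $\eta_j=\xi_j(x+y)-\xi_j(x)\in N_y(A_{s_j}[x])$. All dilations below act on the variable $y$.
By Lemma~\ref{dilation}(2) there are $n$ and $\theta_j\in N_y(A[x])$ such that
$\theta_j=[s_j^n]\eta_j$ over $A_{s_j}[x]$. For every $i$ the element
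$\theta_j-[s_j^n]\eta_i$ of $N_y(A_{s_i}[x])$ vanishes after inverting $s_j$.
By Lemma~\ref{dilation}(1) it is killed by $[s_j^r]$, where $r$ can be chosen independently
of $i$ and $j$. Replacing $\theta_j$ by $[s_j^r]\theta_j$ and $n$ by $n+r$, we get
$$\theta_j(x,y)=\xi_i(x+s_j^ny)-\xi_i(x)\quad\text{over }A_{s_i}\text{ for all }i,j.$$
Write $1=\sum_ja_js_j^n$, put $b_j=a_1s_1^n+\dots+a_js_j^n$ and $b_0=0$, and define
$$\xi=\sum_{j=1}^m\theta_j(b_{j-1}t,a_jt)\in N(A).$$
Over $A_{s_i}$ this element equals
$\sum_j\bigl(\xi_i(b_jt)-\xi_i(b_{j-1}t)\bigr)=\xi_i$.
\end{proof}

The second lemma is a weak form of the well-known excision property of elementary subgroups,
cf.~\cite{Abe,Stavrova}. In this form it follows from continuity alone.

\begin{lemma}\label{excision}
Let $A\subseteq A'$ be rings and let $f\in A$ be a non-zero-divisor in $A'$ such that
$A/fA\to A'/fA'$ is bijective. Then $A_f\cap A'=A$ and
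$$\G(A_f)\cap\E(A'_f)\subseteq\E(A_f)\G(A).$$
\end{lemma}

\begin{proof}
By induction, $A\cap f^nA'=f^nA$ and $A'=A+f^nA'$ for all $n$. Hence $A_f\cap A'=A$ and
$A'_f=A_f+f^nA'$. Let $g=\prod_jx_{\alpha_j}(a_j)\in\G(A_f)$, where $a_j\in A'_f$.
The entries of the matrix $\bigl(\prod_jx_{\alpha_j}(a_j+y_j)\bigr)^{-1}g-1$ are
polynomials in the variables $y_j$ over $A'_f$ without constant terms. So there is $n$ such
that they take values in $A'$ whenever all $y_j$ belong to $f^nA'$. Choose such $y_j$ with
$a_j+y_j\in A_f$. Then $e=\prod_jx_{\alpha_j}(a_j+y_j)$ lies in $\E(A_f)$, and the entries of
$e^{-1}g$ lie in $A_f\cap A'=A$.
\end{proof}

\section{Polar part}\label{PolarSection}

Denote by $A\langle z\rangle$ the localization of $A[z]$ at the set of all monic polynomials.
Put $u=z^{-1}$ and $\cO_A=(1+uA[u])^{-1}A[u]$. Then $A\langle z\rangle=\cO_A[u^{-1}]$, so that
$\cO_A$ is the subring of functions regular at infinity. If $A$ is local, then so is $\cO_A$.

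Injectivity in the next lemma is the monic inversion principle of~\cite{Suslin,Abe,Stavrova}.
We include its short deduction from Lemma~\ref{P1}.

\begin{lemma}\label{LocalPolar}
If $A$ is local, then the map $N_z(A)\to K(A\langle z\rangle)$ is bijective.
\end{lemma}

\begin{proof}
Since $K(A)$ is trivial, $N_z(A)=K(A[z])$. Suppose that $g\in\G(A[z])$ is elementary over
$A\langle z\rangle$. Lemma~\ref{excision} for $A[u]\subseteq\cO_A$ and $f=u$ gives
$g\in\E(A[z^{\pm1}])\G(A[u])$. By Lemma~\ref{P1} the class of $g$ is trivial.

Now let $g\in\G(A\langle z\rangle)$ and let $F$ be the residue field of $A$. The ring
$A\langle z\rangle$ maps onto the field $F(z)$. Multiplying $g$ by an elementary matrix, we
may therefore assume that its image over $F(z)$ is the identity. Embed $A\langle z\rangle$
into $A((u))$. By Lemma~\ref{BigCell} we have $g=g_1g_2$ with $g_1\in\G(A[z])$ and
$g_2\in\G(A[[u]])$. The entries of $g_2$ belong to $\cO_A[u^{-1}]\cap A[[u]]=\cO_A$.
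This ring is local, so $g_2$ is elementary, and $g$ has the same class as $g_1$.
\end{proof}

For a general ring the map of Lemma~\ref{LocalPolar} need not be surjective, but it has a
canonical retraction. We call $P(\xi)$ below the polar part of $\xi$. The same symbol is used
for classes over subrings of $A\langle z\rangle$.

\begin{lemma}\label{polar}
For every ring $A$ there is a homomorphism $P:K(A\langle z\rangle)\to N_z(A)$ with the following
properties.
\begin{enumerate}
\item $P(\xi)=\xi\cdot\xi(0)^{-1}$ for $\xi\in K(A[z])$.
\item $P(\xi)=0$ for $\xi\in K(\cO_A)$.
\item $P$ is natural in $A$ and commutes with all natural homomorphisms
$K_1(\Phi,-)\to K_1(\Phi',-)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi\in K(A\langle z\rangle)$. We claim that there is a unique element $P(\xi)\in N_z(A)$
which has the same image as $\xi$ in $K(A_\p\langle z\rangle)$ for every prime ideal $\p$.
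Uniqueness follows from Lemmas~\ref{LocalPolar} and~\ref{LGP}.

The ring $A_\p\langle z\rangle$ is the filtered colimit of the rings $A_s\langle z\rangle$,
$s\notin\p$. By Lemma~\ref{LocalPolar}, for each $\p$ we can find $s\notin\p$ and an element of
$N_z(A_s)$ having the same image as $\xi$ in $K(A_s\langle z\rangle)$. Finitely many of these
$s$ generate the unit ideal. The corresponding elements agree on overlaps by the uniqueness
just proved. Lemma~\ref{sheaf} patches them to the required element $P(\xi)$.

Uniqueness implies that $P$ is a homomorphism satisfying (3). Properties (1) and (2) hold
because $K$ is trivial on the local rings $A_\p$ and $\cO_{A_\p}$.
\end{proof}

By (3) the polar part is also defined for the functor $SK_1=\varinjlim\SL_n/\E_n$, and it has
the same properties there.

\section{Polynomiality principle}\label{PolySection}

In this section the polar part is used through the following consequence. It says, roughly,
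that a class which has no poles along two coordinate axes extends across their intersection.

\begin{lemma}\label{corner}
Suppose that $\eta\in K(B[u^{\pm1},v^{\pm1}])$ comes both from $K(B[u,v^{\pm1}])$ and from
$N_v(B[u^{\pm1}])$. Then $\eta$ comes from $N_v(B[u])$.
\end{lemma}

\begin{proof}
Let $\eta_1\in K(B[u,v^{\pm1}])$ and $\eta_2\in N_v(B[u^{\pm1}])$ be preimages of $\eta$.
Take polar parts with respect to $z=v$. By Lemma~\ref{polar} the image of
$P(\eta_1)\in N_v(B[u])$ in $N_v(B[u^{\pm1}])$ equals $P(\eta)=P(\eta_2)=\eta_2$.
Hence $P(\eta_1)$ maps to $\eta$.
\end{proof}

For a family $x_0,\dots,x_d$ and a subset $J\subseteq\{0,\dots,d\}$ put $x_J=\sum_{j\in J}x_j$.

\begin{thm}[Polynomiality Principle]\label{polynomial}
For every $\xi\in N(R)$ there exists $d\ge1$ such that
$$\sum_{J\subseteq\{0,\dots,d\}}(-1)^{|J|}\xi(x_J)=0\quad\text{in }K(R[x_0,\dots,x_d]).$$
\end{thm}

\begin{proof}
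Represent $\xi$ by $g\in\G(R[t],tR[t])$ and put $h(a,b)=g(a+b)g(a)^{-1}\in\G(R[a,b])$.
The entries of $h-1$ are divisible by $b$. Choose $d\ge1$ greater than their degrees in $a$. Then
\begin{equation}\label{regular}
h(u^{-1}a,u^db)\in\G\bigl(R[a,b,u],uR[a,b,u]\bigr).
\end{equation}

Put $B=R[x_0,\dots,x_d]$ and let $\Delta\in K(B)$ be the alternating sum from the statement.
For $\lambda\in\Z^{d+1}$ set
$$\Delta^\lambda=\Delta(u^{\lambda_0}x_0,\dots,u^{\lambda_d}x_d)\in K(B[u^{\pm1}]).$$
Denote by $\Sigma$ the set of all $\lambda$ such that $\Delta^\lambda$ comes from $N_u(B)$.

Let $\lambda^{(j)}$ be the vector with $d$ in position $j$ and $-1$ in all other positions.
Grouping each subset $J\not\ni j$ with $J\cup\{j\}$, we see that $\Delta^{\lambda^{(j)}}$ is an
alternating sum of the classes of the matrices $h(u^{-1}x_J,u^dx_j)$.
By~(\ref{regular}) we have $\lambda^{(j)}\in\Sigma$.

Next, we show that $\Sigma$ is closed under addition. Let $\lambda,\mu\in\Sigma$ and put
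$$\eta=\Delta(u^{\lambda_0}v^{\mu_0}x_0,\dots,u^{\lambda_d}v^{\mu_d}x_d)
\in K(B[u^{\pm1},v^{\pm1}]).$$
Substituting $v^{\mu_i}x_i$ for $x_i$ in a preimage of $\Delta^\lambda$, we see that $\eta$
comes from $N_u(B[v^{\pm1}])$. By symmetry it comes from $N_v(B[u^{\pm1}])$.
By Lemma~\ref{corner} it is the image of some $\zeta(u,v)\in N_v(B[u])$. Then $\zeta(u,u)$
belongs to $N_u(B)$ and maps to $\Delta^{\lambda+\mu}$, as required.

It follows that $0=\lambda^{(0)}+\dots+\lambda^{(d)}$ lies in $\Sigma$. Thus, the constant
class $\Delta\in K(B[u^{\pm1}])$ is the image of some $\zeta\in N_u(B)$. Taking polar parts
with respect to $z=u$, we get $\zeta=P(\zeta)=P(\Delta)=0$. So $\Delta$ is trivial over
$B[u^{\pm1}]$, and it remains to put $u=1$.
\end{proof}

The stable counterpart of the next theorem is due to Weibel~\cite{WeibelNK}.

\begin{thm}\label{localization}
For every ring $R$ and every positive integer $n$ the natural map $N(R)\to N(R[1/n])$ induces an
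isomorphism $N(R)[1/n]\cong N(R[1/n])$. In particular, $N(R)$ is uniquely $n$-divisible if $n$ is
invertible in $R$, and each of its elements is killed by a power of $n$ if $n$ is nilpotent in $R$.
\end{thm}

\begin{proof}
Dilations make $N(R)$ a module over the ring $Z$ with $\Z$-basis $[a]$, $a\in\Z$, and
multiplication $[a][b]=[ab]$. The element $[0]$ and the sums $\sum_J(-1)^{|J|}[a_J]$, where
$a_0,\dots,a_d\in\Z$, span an ideal of $Z$. Let $Z_d$ be the quotient ring.
Theorem~\ref{polynomial} with $x_j=a_jt$ shows that every cyclic submodule of $N(R)$ is a
$Z_d$-module for some $d$.

The relations with $a_1=\dots=a_d=1$ say that the $d$-th difference of the function
$a\mapsto[a]$ is constant. Therefore, $[1],\dots,[d]$ generate $Z_d$ additively. The ring
homomorphism
\begin{equation}\label{ghost}
Z_d\to\Z^d,\qquad[a]\mapsto(a,a^2,\dots,a^d),
\end{equation}
takes these generators to linearly independent vectors. Hence it is injective with finite
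cokernel, and every prime ideal of $Z_d$ is contracted from $\Z^d$. A prime ideal of $\Z^d$
contains $(n,n^2,\dots,n^d)$ if and only if it contains $n$. Thus, $n$ and $[n]$ generate ideals of
$Z_d$ with the same radical.

It follows that inverting $n$ on $N(R)$ is the same as inverting $[n]$. The operator $[n]$ is
invertible on $N(R[1/n])$, and by Lemma~\ref{dilation} this group is the localization of
$N(R)$ at $[n]$.
\end{proof}

\begin{cor}\label{weights}
For every ring $R$ we have $N(R)_\Q\cong N(R_\Q)$. If $R$ is a $\Q$-algebra, then $N(R)$ is a
$\Q$-vector space, and $[a]-[b]$ is bijective on it for all $a,b\in\Q$ with $|a|\ne|b|$.
The same statements hold for $NSK_1$.
\end{cor}

\begin{proof}
The first statement is obtained from Theorem~\ref{localization} by passing to the limit.
The map~(\ref{ghost}) identifies $Z_d\otimes\Q$ with $\Q^d$. So for a $\Q$-algebra $R$ the
space $N(R)$ is a direct sum of subspaces indexed by $j\ge1$, on the $j$-th of which $[a]$ acts
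as $a^j$ for all $a\in\Z$, and hence for all $a\in\Q$. There $[a]-[b]$ acts as
$a^j-b^j\ne0$. Finally, $NSK_1$ is the colimit of the nil-groups of the groups $\SL_n$.
\end{proof}

\section{Comparison homomorphism}\label{comparison}

Now we define the map which appears in the main theorem. Let $\mathcal R$ be the Grothendieck
ring of representations of $\G$ on free $\Z$-modules of finite rank. By~\cite{Serre} it equals
$\Z[\Lambda]^W$, where $\Lambda$ is the weight lattice and $W$ is the Weyl group. This is a
polynomial ring in the fundamental representations $\rho_1,\dots,\rho_l$. Let $\mathcal I$ be
its augmentation ideal and put $V=(\mathcal I/\mathcal I^2)_\Q$. The elements
$\rho_j-\dim\rho_j$ form a basis of $V$. The Adams operations $\psi^m:e^\mu\mapsto e^{m\mu}$,
$m\ge1$, act on this space.

The following fact is classical. Recall that the degrees $d_1,\dots,d_l$ of $W$ are at least $2$.

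\begin{lemma}\label{eigenbasis}
The space $V$ has a basis $v_1,\dots,v_l$ such that $\psi^mv_i=m^{d_i}v_i$ for all $m$.
\end{lemma}

\begin{proof}
The substitution $e^\mu\mapsto\exp\mu$ identifies the $\mathcal I$-adic completion of
$\mathcal R_\Q$ with the $W$-invariants of the completed symmetric algebra of $\Lambda_\Q$.
On the component of degree $q$ the operation $\psi^m$ becomes multiplication by $m^q$.
By Chevalley's theorem the invariants form a power series ring in homogeneous elements of
degrees $d_1,\dots,d_l$.
\end{proof}

The Adams operations on $K_1(A)$ are defined by means of representations, see~\cite{Soule}.
Namely, $\psi^m$ takes the class of $a\in\GL_n(A)$ to the value at $a$ of the virtual
representation $\psi^m(\mathrm{id}_n)$ of $\GL_n$. Let $K_1^{(q)}(A)$ be the subspace of
$K_1(A)_\Q$ on which each $\psi^m$ acts as $m^q$. Since $\det\psi^m(x)=(\det x)^m$, this subspace
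lies in $SK_1(A)_\Q$ if $q\ge2$. Denote by $H(A)$ the space of linear maps $V\to SK_1(A)_\Q$
commuting with the Adams operations. Evaluation at $v_1,\dots,v_l$ gives
\begin{equation}\label{H}
H(A)\cong K_1^{(d_1)}(A)\oplus\dots\oplus K_1^{(d_l)}(A).
\end{equation}
As usual, $NH(A)$ and $NK_1^{(q)}(A)$ are the kernels of the maps induced by $A[t]\to A$,
$t\mapsto0$.

For $g\in\G(A)$ let $\beta_g:\mathcal R\to SK_1(A)$ send a representation $\rho$ to the class of
$\rho(g)$. We have
$\beta_g(\rho\rho')=\dim\rho\cdot\beta_g(\rho')+\dim\rho'\cdot\beta_g(\rho)$, so $\beta_g$ vanishes on
$\mathcal I^2$. It commutes with the Adams operations by their definition. Further,
$\beta_{gh}=\beta_g+\beta_h$, and $\beta_g=0$ for a root element $g$ because $SK_1(\Z[t])=0$.
Thus, $g\mapsto\beta_g$ induces a natural homomorphism
$$c:K(A)\to H(A).$$

\section{Rational homotopy type}\label{rational}

In this section $k=\overline\Q$ and $\G$ is regarded as a variety over $k$, pointed by the
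identity. We show that for $k$-algebras $c$ is an isomorphism modulo torsion. The reason is that
$\G$ is rationally a product of motivic spheres. For $\SL_n$ and $\Sp_{2n}$ this is proved
in~\cite[Section~5.2]{AFH} with the help of Suslin matrices. For the other types we use the Bruhat
decomposition instead.

A space is a simplicial Nisnevich sheaf on smooth $k$-schemes~\cite{MV}. Let $\D$ be the
$\A^1$-localization of the derived category of Nisnevich sheaves of $\Q$-vector
spaces~\cite[Section~6.2]{Morel}. Denote by $M(X)\in\D$ the rational chain complex of a space $X$ and by
$\tM(X)$ the reduced complex of a pointed space. Then $M(X\times Y)=M(X)\otimes M(Y)$.
If a complex $F$ is $\A^1$-local, then $\Hom_\D(M(X),F[i])=H^i(X,F)$. This applies to the motivic
complexes $\Q(q)$ and to strictly $\A^1$-invariant sheaves. Let $\cK_q$ be the
Eilenberg--Mac\,Lane space of the complex $\Q(q)[2q-1]$. It is connected for $q\ge2$.
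We use the following results.
\begin{itemize}
\item[(a)]
For a smooth affine $k$-scheme $X$ the natural map $K(k[X])\to[X,\G]_{\A^1}$ is bijective.
This is the combination of~\cite[Theorem~4.3.1]{AHW} and~\cite[Theorem~1.3]{Stavrova}.
\item[(b)]
Let $\cB$ be the $\A^1$-localization of the classifying space of $\G$. Since $\G$ is
$\A^1$-connected, $\cB$ is simply connected and $\Omega\cB$ is the $\A^1$-localization of $\G$.
The homotopy sheaves of $\cB$ are strictly $\A^1$-invariant
(Morel~\cite[Corollary~6.2 and Theorem~6.46]{Morel}).
\item[(c)]
For $q\ge2$ the fundamental class $\A^q\setminus0\to\cK_q$ is a rational $\A^1$-weak
equivalence (Asok--Fasel--Hopkins~\cite[Theorem~5]{AFH}). In particular, it induces an
isomorphism in $\D$.
\item[(d)]
For smooth $X$ the Chern character $K_n(X)_\Q\to\bigoplus_qH^{2q-n}(X,\Q(q))$ is a natural
multiplicative isomorphism, under which the $q$-th summand corresponds to the Adams eigenspace of
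weight $q$ (Bloch, Levine~\cite{LevineChow}; see also~\cite{Riou}).
\item[(e)]
Let $\gamma\in\G(k[\G])$ be the generic element. The products
$\beta_\gamma(\rho_{j_1})\cdots\beta_\gamma(\rho_{j_r})$, where $j_1<\dots<j_r$ and $r\ge0$, form a basis
of the $K_*(k)$-module $K_*(k[\G])$ (Levine~\cite{Levine}).
\end{itemize}

Put $L=\tM(\Gm)$, so that $\tM(\A^q\setminus0)=L^{\otimes q}[q-1]$. Let $\cT$ be the thick
subcategory of $\D$ generated by the objects $L^{\otimes q}$ with $q\ge2$.

\begin{lemma}\label{Tate}
For $q\ge2$ we have $L^{\otimes q}\cong\Q(q)[q]$. Consequently, an object $C$ of $\cT$ is zero
provided that $\Hom_\D(C,\Q(q)[i])=0$ for all $q\ge2$ and $i\in\Z$.
\end{lemma}

\begin{proof}
The space $\cK_q$ is a simplicial sheaf of $\Q$-vector spaces. Evaluating formal linear
combinations, we get an exact sequence of complexes
$$0\to J\to\tM(\cK_q)\to\Q(q)[2q-1]\to0.$$
Multiplication by $2$ on $\cK_q$ induces an endomorphism $e$ of this sequence. The rational
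homology of a stalk of $\cK_q$ is the graded symmetric algebra on its homotopy groups, and $e$
acts on the $j$-th symmetric power as $2^j$. The homology of the stalk of $J$ is the sum of the
powers with $j\ge2$. Hence $e-2$ is an automorphism of $J$ in $\D$.

Clearly, $e-2$ is zero on the third term. It is zero in $\D$ on the middle term as well, because
under the isomorphism~(c) the map $e$ corresponds to the self-map of degree $2$ of the suspension
$\A^q\setminus0\simeq S^{q-1}\wedge\Gm^{\wedge q}$. Therefore, $(e-2)^2=0$ on $J$. So $J=0$ in $\D$,
which proves the first statement. If $C$ is as in the second statement, then it has no nonzero
morphisms to objects of $\cT$, in particular to itself.
\end{proof}

The next lemma depends on $\G$ being simply connected.

\begin{lemma}\label{Bruhat}
$\tM(\G)\in\cT$.
\end{lemma}

\begin{proof}
Let $Z\cong\Gm^a\times\A^b$ be a closed subvariety of codimension $r$ in a smooth variety $X$.
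Its normal bundle is trivial, as are all vector bundles on $Z$. Homotopy purity~\cite{MV} gives
a triangle
$$M(X\setminus Z)\to M(X)\to M(Z)\otimes L^{\otimes r}[r],$$
where $M(Z)=(\Q\oplus L)^{\otimes a}$. If $r\ge2$, then the third term lies in $\cT$. If $r=1$, then its
projection to $L[1]$ is an isomorphism modulo $\cT$.

The cell $\G_w=B^-wB^+$, $w\in W$, has the above form, and its codimension is the length of $w$.
Let $X\subseteq\G$ be the union of the big cell $\G_1$ and the cells $\G_{s_j}$ of the simple
reflections. Let $Y\subseteq\A^l$ consist of the points with at most one zero coordinate.
Removing the other strata one by one, we see that $M(X)\to M(\G)$ and $M(Y)\to M(\A^l)$ are
isomorphisms modulo $\cT$.

Let $\delta_j\in k[\G]$ be the diagonal matrix coefficient of $\rho_j$ at a highest weight
vector. It is invertible on $X\setminus\G_{s_j}$ and vanishes along $\G_{s_j}$. The order of
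vanishing is one, as is seen by restriction to the $j$-th fundamental subgroup $\SL_2$. Hence
$\delta=(\delta_1,\dots,\delta_l)$ maps $X$ to $Y$ transversally to the coordinate hyperplanes and
induces a morphism of purity triangles. On the first terms it is the map $M(\G_1)\to M(\Gm^l)$.
This is an isomorphism, since the fundamental weights form a basis of the character lattice of the
maximal torus. On the third terms it is, modulo $\cT$, the identity map of $L[1]^{\oplus l}$.
Thus, $M(X)\to M(Y)$ is an isomorphism modulo $\cT$, and so is $M(\G)\to M(\A^l)=\Q$.
\end{proof}

By~(\ref{H}) and~(d) the components of $c(\gamma)$ are classes
$c_i\in H^{2d_i-1}(\G,\Q(d_i))$. They vanish at the identity and define a pointed map
$$\varphi:\G\to\cK=\cK_{d_1}\times\dots\times\cK_{d_l}.$$
For smooth affine $X$ the induced map $[X,\G]_{\A^1}\to[X,\cK]_{\A^1}=H(k[X])$ coincides with $c$ by
naturality. Taking $X=\G\times\G$, we see that $\varphi$ is a map of $H$-spaces.

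\begin{lemma}\label{homology}
The morphism $\tM(\varphi)$ is an isomorphism.
\end{lemma}

\begin{proof}
By (c) we have $M(\cK)\cong M\bigl(\prod_i(\A^{d_i}\setminus0)\bigr)$. Therefore, $\tM(\cK)\in\cT$, and the
square-free monomials in the $l$ tautological classes form a basis of $H^*(\cK,\Q(*))$ over
$H^*(k,\Q(*))$. By (e) the ring $K_*(k[\G])_\Q$ is the tensor product of $K_*(k)_\Q$ and the
exterior algebra of $V$. Using the basis $v_1,\dots,v_l$ and (d), we conclude that the square-free
monomials in $c_1,\dots,c_l$ form a basis of $H^*(\G,\Q(*))$. So $\varphi$ induces an isomorphism
on rational motivic cohomology. The cone of $\tM(\varphi)$ lies in $\cT$ by Lemma~\ref{Bruhat} and
vanishes by Lemma~\ref{Tate}.
\end{proof}

The passage from homology to homotopy is the same as in topology.

\begin{lemma}\label{smooth}
For a smooth $k$-algebra $S$ the kernel and the cokernel of $c:K(S)\to H(S)$ are torsion groups.
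\end{lemma}

\begin{proof}
Call a pointed space $Z$ rational if the derived pointed mapping space functor $\Map_*(-,Z)$ inverts
every map that is inverted by $\tM$. Eilenberg--Mac\,Lane spaces of $\A^1$-local complexes of sheaves
of $\Q$-vector spaces are rational, and homotopy limits of rational spaces are rational.

Let $\cB\to\cB_\Q$ be the stalkwise rationalization, see~\cite[Section~2.3]{AFH}, and put
$\pi_n=\pi_n(\cB)$. The homotopy sheaves of $\cB_\Q$ are $\pi_n\otimes\Q$. Since
$H^*(X,\pi_n\otimes\Q)=H^*(X,\pi_n)_\Q$ for smooth $X$, they are strictly $\A^1$-invariant by (b).
The space $\cB_\Q$ is the homotopy limit of its Postnikov tower, which consists of principal
fibrations. Hence $\cB_\Q$ and $\Omega\cB_\Q$ are rational.

The map $\G\to\Omega\cB\to\Omega\cB_\Q$ is an $\A^1$-equivalence followed by a stalkwise rational
homology equivalence, so it is inverted by $\tM$. By Lemma~\ref{homology} the same is true for
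$\varphi$. Both targets are rational. It follows that there is an equivalence $\Omega\cB_\Q\simeq\cK$
under $\G$. It respects the multiplications, because this can be checked after composing with
the map from $\G\times\G$. Put $X=\Spec S$. By (a) we have identified $c$ with the homomorphism
$$\pi_1\Map(X,\cB)\to\pi_1\Map(X,\cB_\Q).$$

Here $\cB$ may be replaced by its Postnikov section $\cB_n$ with $n>\dim X+1$.
For $j\ge1$ the groups $\Gamma_{j,n}=\pi_j\Map(X,\cB_n)$ fit into exact sequences
$$\Gamma_{j+1,n-1}\to H^{n-j}(X,\pi_n)\to\Gamma_{j,n}\to\Gamma_{j,n-1}\to H^{n-j+1}(X,\pi_n),$$
in which the second arrow has central image. These map to the analogous sequences for $\cB_\Q$.
Rationalization of nilpotent groups is exact~\cite[Chapter~I]{HMR}. By induction on $n$, the groups
$\Gamma_{j,n}$ are nilpotent and their counterparts for $\cB_\Q$ are their rationalizations.
\end{proof}

Now we remove the smoothness assumption. The argument is a simple instance of the principle,
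due to Bhatt and Lurie, that connective $K$-theory is left Kan extended from smooth
algebras~\cite[Appendix~A]{EHKSY}.

\begin{cor}\label{ModTorsion}
For every $\overline\Q$-algebra $A$ the kernel and the cokernel of $c:K(A)\to H(A)$ are torsion
groups.
\end{cor}

\begin{proof}
The components~(\ref{H}) of an element $\tau\in H(A)$ are rational multiples of classes of
matrices. So they come from $K_1(S)_\Q$ under a homomorphism $S=k[\GL_n^l]\to A$. Taking the
parts of weights $d_1,\dots,d_l$, we lift $\tau$ to $H(S)$. By Lemma~\ref{smooth} a nonzero multiple
of $\tau$ lies in the image of $c$.

Let $g\in\G(A)$ and $c(g)=0$. Replacing $g$ by a power, we may assume that every $\rho_j(g)$ is a
product of elementary transvections in some $\SL_n(A)$. Replace the parameters of all these
transvections by independent variables $y$ and denote the resulting products by $e_j$.
There is a homomorphism $k[\G][y]\to A$ which takes $\gamma$ to $g$ and each matrix
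$\rho_j(\gamma)e_j^{-1}$ to the identity. It factors through the smooth algebra $S$ obtained by
inverting the leading principal minors of these matrices. Over $S$ they are elementary by Gauss
elimination. Hence $c(\gamma)=0$ in $H(S)$. By Lemma~\ref{smooth} a power of $\gamma$ lies in
$\E(S)$, and so a power of $g$ lies in $\E(A)$.
\end{proof}

\section{Descent}\label{descent}

Statement (c) of the previous section is not available over $\Q$, since it requires a field that
is not formally real. For this reason we descend from $\overline\Q$ to $\Q$ at the level of
nil-groups. The method is to realize a number field as a divisor on the projective line and to
patch along this divisor, as Fedorov and Panin do for torsors in~\cite{FedorovPanin}. We need the
following special case of a theorem on totally isotropic groups.

\begin{lemma}[{\v Cesnavi\v cius--Fedorov~\cite[Theorem~4.2]{CF}}]\label{torsor}
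Let $B$ be a ring. A $\G$-torsor over $\PP^1_B$ which is trivial at infinity is trivial over $\A^1_B$.
\end{lemma}

\begin{lemma}\label{DescentLemma}
Let $R$ be a $\Q$-algebra, $F$ a number field, and $R'=R\otimes_\Q F$.
\begin{enumerate}
\item The map $N(R)\to N(R')$ is injective.
\item If $\tau\in NH(R)$ and the image of $\tau$ in $NH(R')$ lies in $c(N(R'))$, then $\tau\in c(N(R))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F=\Q(\theta)$ and let $f\in\Q[z]$ be the monic minimal polynomial of $\theta$. Write
$f=(z-\theta)f_1$ in $F[z]$ and put
$$B=R[t],\qquad A=B[z],\qquad A'=R'[t,z]_{f_1}.$$
The extension $A\subseteq A'$ is \'etale, $f$ is a non-zero-divisor in $A'$, and $A/fA=A'/fA'$.
Note that $A_f\subseteq B\langle z\rangle$ and $t/f\in\cO_B$. Choose $a,b\in\Q$ with
$0<f(a)<f(b)$ and put $\partial=[1/f(a)]-[1/f(b)]$. By Corollary~\ref{weights} the operator
$\partial$ is bijective on $N(R)$ and injective on $NH(R)$.

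(1) Suppose that $\xi\in N(R)$ vanishes over $R'$. Then $\xi(t/f)\in K(A_f)$ vanishes over $A'_f$.
By Lemma~\ref{excision} it is the image of some $\kappa\in K(B[z])$. Lemma~\ref{polar} gives
$\kappa\cdot\kappa(0)^{-1}=P\bigl(\xi(t/f)\bigr)=0$. Thus, $\xi(t/f)$ comes from $K(B)$.
Comparing its values at $z=a$ and $z=b$, we get $\partial\xi=0$, whence $\xi=0$.

(2) Let $g\in\G(R'[t])$ be such that $c(g)=\tau$ over $R'[t]$. The complement of the divisor
$f=0$ in $\PP^1_B$ and the scheme $\Spec A'$ form an elementary Nisnevich covering of $\PP^1_B$.
Their fibre product is $\Spec A'_f$. Glue the trivial torsors on these two schemes by means of
$g(t/f)$. By Lemma~\ref{torsor} the resulting torsor is trivial over $\Spec A$. This means that
$$g(t/f)=hh'\quad\text{for some }h\in\G(A_f)\text{ and }h'\in\G(A').$$

We regard $H$ as a subfunctor of $H'=\Hom\bigl(V,SK_1(-)_\Q\bigr)$, which is a sum of $l$ copies of
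$SK_1(-)_\Q$. The polar part is defined on $H'$ componentwise and commutes with $c$ by
Lemma~\ref{polar}(3). The element $\tau(t/f)-c(h)\in H'(A_f)$ agrees over $A'_f$ with
$c(h')\in H'(A')$. By Karoubi's exact sequence
$$K_1(A)\to K_1(A_f)\oplus K_1(A')\to K_1(A'_f),$$
see~\cite[Section~V.7]{Kbook}, it is the image of some $\kappa\in H'(B[z])$. Since $\tau(t/f)$ has
zero polar part, $\kappa-\kappa(0)=-c(P(h))$. Denote by $\eta\in K(A_f)$ the class of $h$
multiplied by $P(h)^{-1}$. Then
$$\tau(t/f)=c(\eta)+\kappa(0).$$
Evaluation at $z=a$ and $z=b$ gives $\partial\tau=c(\zeta)$, where
$\zeta=\eta(a)\eta(b)^{-1}\in K(R[t])$. As $\partial\tau$ vanishes at $t=0$, we may replace $\zeta$ by
$\zeta\cdot\zeta(0)^{-1}$ and assume that $\zeta\in N(R)$. Write $\zeta=\partial\xi$ with $\xi\in N(R)$.
Then $\partial\bigl(\tau-c(\xi)\bigr)=0$, and hence $\tau=c(\xi)$.
\end{proof}

\section{Computation of the nil-groups}

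We are ready to prove the main result.

\begin{thm}\label{main}
Let $\Phi$ be a reduced irreducible root system of rank $l\ge2$ and let $d_1,\dots,d_l$ be the
degrees of its Weyl group. For every commutative ring $R$ the homomorphism $c$ induces a natural
isomorphism
$$NK_1(\Phi,R)\otimes\Q\cong NK_1^{(d_1)}(R)\oplus\dots\oplus NK_1^{(d_l)}(R).$$
If $R$ is a $\Q$-algebra, then the left hand side equals $NK_1(\Phi,R)$.
\end{thm}

\begin{proof}
The last statement is contained in Corollary~\ref{weights}. By the same corollary neither side
changes when $R$ is replaced by $R_\Q$. In view of~(\ref{H}) we have to show that
$c:N(R)\to NH(R)$ is bijective for every $\Q$-algebra $R$.

First, let $R$ be a $\overline\Q$-algebra. The map in question is a retract of
$c:K(R[t])\to H(R[t])$, so its kernel and cokernel are torsion groups by
Corollary~\ref{ModTorsion}. They are also $\Q$-vector spaces by Corollary~\ref{weights}.
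Hence both are zero.

Now let $R$ be an arbitrary $\Q$-algebra. The functors $N$ and $NH$ commute with filtered
colimits, and $R\otimes\overline\Q$ is the union of the rings $R\otimes F$ over all number fields $F$.
By the previous paragraph, an element of the kernel of $c$ vanishes in some $N(R\otimes F)$, and
an element of $NH(R)$ lies in the image of $c$ over some $R\otimes F$.
Lemma~\ref{DescentLemma} completes the proof.
\end{proof}

The theorem extends formally to congruence subgroups and to graded rings, in particular to
polynomial rings in several variables. For an ideal $I$ of $A$ let $\E(A,I)$ be the normal closure
in $\E(A)$ of the root elements of level $I$, and put $K_1(\Phi,A,I)=\G(A,I)/\E(A,I)$.

\begin{cor}
Let $R$ be a $\Q$-algebra.
\begin{enumerate}
\item For every ideal $I$ of $R$ we have $NK_1(\Phi,R,I)\cong\bigoplus_iNK_1^{(d_i)}(R,I)$.
\item If $R=\bigoplus_{j\ge0}R_j$ is graded, then
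$$\ker\bigl(K_1(\Phi,R)\to K_1(\Phi,R_0)\bigr)\cong
\bigoplus_i\ker\bigl(K_1^{(d_i)}(R)\to K_1^{(d_i)}(R_0)\bigr).$$
\end{enumerate}
\end{cor}

\begin{proof}
(1) For a ring $A$ with an ideal $I$ put $\tilde A=A\times_{A/I}A$ and let $J$ be the kernel of the
first projection, which is a retraction. The splitting principle
(\cite[Proposition~1.6]{Abe}, \cite[Lemma~1.4]{ApteStepanov}) states that
$\E(\tilde A)\cap\G(\tilde A,J)=\E(\tilde A,J)$. The second projection identifies $\G(\tilde A,J)$
with $\G(A,I)$ and $\E(\tilde A,J)$ with $\E(A,I)$. Thus, $K_1(\Phi,A,I)$ is the kernel of
$K(\tilde A)\to K(A)$. The same holds stably, and this defines the weights on $K_1(A,I)$.
It remains to apply Theorem~\ref{main} to $\tilde R$ and $R$.

(2) We use the Swan--Weibel homotopy $R\to R[t]$, which multiplies $R_j$ by $t^j$. At $t=1$ it
is the identity, and at $t=0$ it is the projection onto $R_0$. Hence the map between the two
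kernels is a retract of $c:N(R)\to NH(R)$.
\end{proof}

The right hand side of Theorem~\ref{main} is computable. Let $R$ be essentially of finite type over
a field of characteristic zero, and take differential forms over $\Q$.
By~\cite[Theorems~0.1 and~5.1]{CHWW} we have $NK_1^{(q)}(R)\cong T^{(q)}(R)\otimes t\Q[t]$, where
\begin{equation}\label{typical}
T^{(2)}(R)=\coker\bigl(\Omega^1_R\to H^0_{\cdh}(R,\Omega^1)\bigr),\qquad
T^{(q)}(R)=H^{q-2}_{\cdh}(R,\Omega^{q-1})\quad\text{for }q\ge3.
\end{equation}
Thus, $\G(\Phi,R[t])=\G(\Phi,R)\E(\Phi,R[t])$ if and only if $T^{(d_i)}(R)=0$ for all $i$.
We finish with an example showing that no degree can be omitted from this criterion.
The computation follows the treatment of cones in~\cite{CHWWcones}.

\begin{cor}\label{cone}
Let $d\ge2$ and $R=\Q[x_1,\dots,x_{2d-1}]/(x_1^2+\dots+x_{2d-1}^2)$. Then
$\G(\Phi,R[t])=\G(\Phi,R)\E(\Phi,R[t])$ if and only if $d\notin\{d_1,\dots,d_l\}$.
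\end{cor}

\begin{proof}
It suffices to show that for $q\ge2$ the space $T^{(q)}(R)$ is nonzero exactly when $q=d$.
Let $Y$ be the blow-up of $\Spec R$ at the vertex. It is a line bundle over its exceptional divisor
$X$, a smooth quadric of dimension $2d-3$. By cdh-descent, for $p\ge1$ the group
$H^j_{\cdh}(R,\Omega^p)$ is the kernel of the split surjection $H^j(Y,\Omega^p)\to H^j(X,\Omega^p)$.
The component of degree $m>0$ of $\Omega^p_Y$ is an extension of $\Omega_X^{p-1}(m)$ by
$\Omega_X^p(m)$. The projection is contraction with the Euler vector field, and it is split
$\Q$-linearly by the exterior derivative divided by $m$. Therefore,
$$H^j_{\cdh}(R,\Omega^p)=\bigoplus_{m>0}
\Bigl(H^j\bigl(X,\Omega^p(m)\bigr)\oplus H^j\bigl(X,\Omega^{p-1}(m)\bigr)\Bigr).$$
By Snow's computation for quadrics~\cite[Section~4]{Snow}, for $j,m>0$ the group
$H^j(X,\Omega^p(m))$ is nonzero if and only if $p+j=\dim X$ and $m=p-j$.
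Together with~(\ref{typical}) this settles the case $q\ge3$.

Let $q=2$. If $d\ge3$, then $\Omega^1_R$ has projective dimension one and hence depth $2d-3\ge2$
at the vertex. So every $1$-form on the smooth locus comes from $\Omega^1_R$, and $T^{(2)}(R)=0$.
If $d=2$, then the components of degree one of $\Omega^1_R$ and $H^0_{\cdh}(R,\Omega^1)$ have
dimensions $3$ and $4$, so that $T^{(2)}(R)\ne0$.
\end{proof}

For instance, over the six-dimensional cone ($d=4$) homotopy invariance holds for $\SL_3$ and for
all five exceptional groups, and it fails for every other $\Phi$ of rank at least $2$.

\end{document}
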